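\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1}}

\title[Type II rates for the 4D heat equation]{Classification of the type II blow-up rates for the four dimensional radial energy critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study radial solutions of $\partial_tv-\Delta v-v^3=0$ on $\R^4$. Filippas, Herrero and Vel\'azquez formally derived the type II blow-up rates
\[
\|v(t)\|_{L^\infty}\approx\frac{|\log(T-t)|^{\frac{2L}{2L-1}}}{(T-t)^L},\qquad L=1,2,\dots
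\]
Schweyer constructed a solution with $L=1$, and Li, Sun and Wang one with $L=2$. We prove that this list is exact: every radial type II blow-up solution with bounded initial data has one of these rates, and every $L$ occurs. We assume no energy bound, no decay at infinity and no closeness to the ground state. We also determine the final profile at the origin.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
For bounded initial data, the equation
\[
\partial_tv-\Delta v=|v|^{p-1}v\quad\text{on }\R^d
\]
has a classical solution on a maximal time interval $(0,T)$. When $T<\infty$, the blow-up is of type I if $(T-t)^{1/(p-1)}\|v(t)\|_{L^\infty}$ stays bounded, and of type II otherwise. Only type I occurs for $p<p_S=\frac{d+2}{d-2}$ \cite{GMS}. Above the Joseph--Lundgren exponent, Herrero and Vel\'azquez \cite{HV} constructed radial type II solutions with a discrete set of rates. Mizoguchi \cite{Mi} showed that no other rate occurs for nonnegative radial solutions, under additional assumptions on the data.

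At the energy critical exponent $p=p_S$, nonnegative radial solutions are of type I \cite{MM}. Filippas, Herrero and Vel\'azquez \cite{FHV} predicted sign-changing type II solutions for $3\le d\le6$. For $d=4$ their rates are
\begin{equation}\label{FHV}
\|v(t)\|_{L^\infty}\approx\frac{|\log(T-t)|^{\frac{2L}{2L-1}}}{(T-t)^L},\qquad L=1,2,\dots
\end{equation}
Schweyer \cite{Sc} realized the rate $L=1$; see \cite{dPMWZ} for several blow-up points. Li, Sun and Wang \cite{LSW} realized $L=2$ by adapting the method of Rapha\"el and Schweyer \cite{RS}. They indicated, without giving the proof, that their argument extends to larger $L$. A higher speed solution was also obtained by inner--outer gluing in \cite{Z}. For $d=3,5,6$ we refer to \cite{dP3,dP5,Ha5,Ha6}.

The converse problem is to describe all solutions. Aryan \cite{Ar} proved soliton resolution for radial solutions that are bounded in $\dot H^1$. In this class there is no finite time blow-up if $d\ge7$ (K.~Kim and Merle \cite{KM}) or $d=6$ (Jeong and T.~Kim \cite{JK}). Miura, Takahashi and Zhou \cite{MTZ} excluded type II blow-up altogether for $d\ge7$. For $d=3,4,5$, T.~Kim \cite{Ki} proved that an $\dot H^1$-bounded radial blow-up solution carries exactly one bubble. He left open the law of its scale and its dependence on the radiation. In this paper we settle these questions for finite time blow-up in dimension four, without the $\dot H^1$ bound.

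\subsection{Statement of the result}
We consider
\begin{equation}\label{eq}
\partial_tv-\Delta v-v^3=0\quad\text{on }(0,T)\times\R^4,\qquad v(0)=v_0.
\end{equation}
Its ground state and energy are
\[
Q(r)=\frac1{1+r^2/8},\qquad E(v)=\frac12\int|\nabla v|^2-\frac14\int v^4.
\]

\begin{thm}[Classification]\label{thm1}
Let $v_0\in L^\infty(\R^4)$ be radial, and assume that the solution of \eqref{eq} has a type II blow-up at $T<\infty$. Then there are an integer $L\ge1$, a constant $c>0$ and a sign $\iota$ such that, with
\begin{equation}\label{rate}
\lambda(t)=c\,\frac{(T-t)^L}{|\log(T-t)|^{\frac{2L}{2L-1}}},
\end{equation}
we have $\lambda(t)v(t,\lambda(t)\,\cdot)\to\iota Q$ uniformly on $\R^4$ as $t\to T$. In particular $\lambda(t)\|v(t)\|_{L^\infty}\to1$.

Moreover, the origin is an isolated blow-up point, and $v^*(x)=\lim_{t\to T}v(t,x)$ satisfies
\begin{equation}\label{profile}
v^*(x)=(1+o(1))\,\iota\,\frac{(-1)^L\,2(2L-1)\,c}{4^{L-1}(L-1)!}\;\frac{|x|^{2L-2}}{\big|\log|x|^2\big|^{\frac1{2L-1}}}\qquad\text{as }x\to0.
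\end{equation}
\end{thm}

\begin{thm}[Existence]\label{thm2}
For every integer $L\ge1$ and every $\alpha^*>0$ there is a radial $v_0\in C_c^\infty(\R^4)$ with $E(Q)<E(v_0)<E(Q)+\alpha^*$ whose solution blows up as in Theorem \ref{thm1}, with this $L$ and $\iota=1$. Furthermore $v^*\in\dot H^1$ and
\begin{equation}\label{H1conv}
v(t)-\frac1{\lambda(t)}Q\Big(\frac{\cdot}{\lambda(t)}\Big)\to v^*\quad\text{in }\dot H^1\text{ as }t\to T.
\end{equation}
\end{thm}

\begin{rem}
(i) The main result is Theorem \ref{thm1}. Theorem \ref{thm2} shows that it is sharp; for $L=2$ it is the theorem of \cite{LSW}. By scaling, every $c>0$ occurs. By \eqref{profile}, the final profile determines $L$, $c$ and $\iota$, and it is never smooth at the origin.

(ii) By \cite{Ar}, every $\dot H^1$-bounded radial blow-up is of type II, so Theorem \ref{thm1} applies to it. A general type II solution could a priori have a bubble on top of the ODE profile, as happens for $d=6$ \cite{Ha6}. We show that this is impossible for $d=4$.

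(iii) Radial symmetry is essential to the proof. We make no claim about nonradial solutions or about other dimensions.
\end{rem}

\subsection{Notations}
We write $r=|y|$, and $B_R$ for the ball of radius $R$ about the origin. Integrals and $L^p$ norms are taken with respect to $dy/2\pi^2$. Thus $\int f=\int_0^\infty fr^3dr$ for radial $f$, and we put $(f,g)=\int fg$. We fix a smooth radial cutoff $\chi$, equal to $1$ on $B_1$ and supported in $B_2$, and let $\chi_R=\chi(\cdot/R)$. Set
\[
f_\mu=\mu^{-1}f(\cdot/\mu),\qquad\Lambda=1+y\cdot\nabla,\qquad H=-\Delta-3Q^2.
\]
Then $\Lambda Q=2Q^2-Q$, $H\Lambda Q=0$, $H(Q^2)=-Q^3$ and $\int Q^3=16$. The resonance at scale $\mu$ is
\[
Z=-\partial_\mu Q_\mu=2Q_\mu^2-\mu^{-1}Q_\mu=\frac{8(8\mu^2-r^2)}{(8\mu^2+r^2)^2}.
\]
We have $Q_\mu\lesssim r^{-1}$, $|Z|\le8r^{-2}$ and $|\partial_\mu Z|\lesssim\mu^{-1}Q_\mu^2$. We write $N(\eps)=3Q_\mu\eps^2+\eps^3$. We fix a nonzero radial function $0\le\Phi\in C_c^\infty(B_1)$, so that $(\Phi,\Lambda Q)>0$, and take $\Psi\in C_c^\infty$ from Lemma \ref{coer}.

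Let $\rho=e^{-r^2/4}$, $\langle f,g\rangle=\int fg\rho$ and $\|f\|^2=\langle f,f\rangle$. The operator $A=-\Delta+\frac12\Lambda$ is self-adjoint for this product. We set $\|f\|_s=\|A^{s/2}f\|$, so that $\|f\|_1^2=\|\nabla f\|^2+\frac12\|f\|^2$. The radial eigenfunctions of $A$ are the Laguerre polynomials $\phi_j=\mathsf L^{(1)}_j(r^2/4)$, $j\ge0$, and
\begin{equation}\label{lag}
A\phi_j=(j+\tfrac12)\phi_j,\qquad\phi_j(0)=j+1,\qquad\|\phi_j\|^2=8(j+1),\qquad\langle\phi_j,r^{-2}\rangle=2.
\end{equation}

\subsection{Strategy of the proof}
We work with the solution $w(\tau,y)$ in self-similar variables.

\step{1: One bubble.} The Giga--Kohn monotonicity formula shows that $w$ is close to a steady state at every scale. Testing against the resonance then excludes all configurations except $w=Q_\mu+\eps$ with $\mu\to0$ and $\eps$ small. This test is in the spirit of the refined modulation estimates of \cite{RS,KM,Ki}. For $\dot H^1$-bounded solutions the one-bubble conclusion is due to \cite{Ar,Ki}.

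\step{2: The reduced system.} We need no approximate profile. As in \cite{CMR,KM}, the dissipation controls $\eps$ near the bubble. Seen from the parabolic region, the bubble is a point source, and the coefficients of $w$ along the $\phi_j$ satisfy
\[
a_j'+(j+\tfrac12)a_j\approx2\mu.
\]
The quantity $\langle w,Z\rangle$ obeys an unstable equation, so it must be negligible. If the mode $k$ dominates, this means $a_k\approx-4\mu|\log\mu|$. The two relations give \eqref{rate} with $L=k+1$. The selection of a dominant mode is in the tradition of \cite{FK,MZ}, and we carry it out with a slowly varying envelope as in \cite{Tao}.

\step{3: Finite order of vanishing.} The main difficulty is to exclude a collapse faster than every power of $T-t$. We use a frequency function in the spirit of \cite{AN,Po}, built from the Giga--Kohn energy minus $E(Q)$. The bubble destroys its monotonicity. However, a Pohozaev type cancellation and the relation of Step 2 make the defect integrable.

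\step{4: Construction.} The estimates of Step 2 also hold on a finite time interval if the unstable modes vanish at its end. A degree argument, as in \cite{HV}, produces such solutions on arbitrarily long intervals.

\smallskip
Section \ref{s2} contains Step 1, and Section \ref{s3} the estimates of Step 2. Theorem \ref{thm1} is proved in Section \ref{s4} and Theorem \ref{thm2} in Section \ref{s5}. The appendix collects three coercivity lemmas.

\section{REDUCTION TO ONE BUBBLE}\label{s2}

\subsection{Self-similar variables}
Let $v$ be a radial solution of \eqref{eq} with bounded data and $T<\infty$. For $x_0\in\R^4$ and $T/2\le t_1\le T$, the function
\[
w(\tau,y)=\sqrt{t_1-t}\;v\big(t,x_0+y\sqrt{t_1-t}\big),\qquad\tau=-\log(t_1-t),
\]
solves
\begin{equation}\label{w}
w_\tau+Aw=w^3.
\end{equation}
Let $E_\rho(w)=\frac12\|w\|_1^2-\frac14\int w^4\rho$. We use three results of Giga and Kohn.

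\smallskip
(G1) (\cite{GK2}, \cite[Proposition 23.8]{QS}) We have $\frac d{d\tau}E_\rho(w)=-\|w_\tau\|^2$ and $\|w\|^4\lesssim E_\rho(w)$. Moreover $\int_\tau^{\tau+1}\!\int(|\nabla w|^2+w^4)\rho$ is bounded in terms of $E_\rho(w(\tau))$.

(G2) (\cite[Theorem 1]{GK1}) The only bounded solutions of $Aw=w^3$ on $\R^4$ are $0$ and $\pm2^{-1/2}$.

(G3) (\cite[Theorem 2.1]{GK3}) There is $\epsilon>0$ such that if $|v|\le\epsilon(T-t)^{-1/2}$ near $(T,x_0)$, then $v$ is bounded near $(T,x_0)$.

\smallskip
Since $v$ and $\nabla v$ are bounded at time $T/4$, the bounds in (G1) are uniform in $(t_1,x_0)$. Taking $t_1=t_0+\ell^2$, we get for $t_0\ge T/2$ and $\ell^2\le\frac12(T-t_0)$
\begin{equation}\label{morrey}
\int_{t_0-\ell^2}^{t_0}\int_{|x-x_0|<\ell}\big(v_t^2+\ell^{-2}|\nabla v|^2+\ell^{-2}v^4\big)\lesssim1.
\end{equation}
From now on $w$ is centered at $(t_1,x_0)=(T,0)$.

\subsection{Decomposition of the flow}

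\begin{prop}[One bubble]\label{one}
Assume that the blow-up is of type II. Then $|w|+|\nabla w|\lesssim1$ for $r\ge\frac12$, and $w(\tau)\to0$ in $C^1_{loc}(\R^4\setminus0)$. After replacing $v$ by $-v$ if necessary, there is a $C^1$ function $\mu(\tau)>0$ such that $\eps=w-Q_\mu$ satisfies $(\eps,\Phi_\mu)=0$ and
\[
\mu+\sup_{r>0}\frac{|\eps|}{r^{-1}+r^{1/2}}+\mu\|\eps\|_{L^\infty}\to0\qquad\text{as }\tau\to\infty.
\]
\end{prop}

\begin{proof}
\step{1: Pointwise bound.} We follow \cite{MM}. Let $t_0\ge T/2$, $x_0\ne0$ and $\ell=\frac12\min(|x_0|,\sqrt{T-t_0})$. By \eqref{morrey} and radial symmetry, $V(s,z)=\ell v(t_0+\ell^2s,|x_0|+\ell z)$ is bounded in $H^1$ of the planar rectangle $(-1,0)\times(-\frac12,\frac12)$. Hence it is bounded in every $L^q$, $q<\infty$. It solves
\[
V_s=V_{zz}+\frac3{z+|x_0|/\ell}V_z+V^3,
\]
so interior estimates bound $V$ and its derivatives at $(0,0)$. Thus, for large $\tau$,
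\begin{equation}\label{point}
|\nabla^iw|\lesssim_i(1+r^{-1})^{1+i}.
\end{equation}

\step{2: Limits at each scale.} Let $\tau_n\to\infty$. Since $\int^\infty\|w_\tau\|^2d\tau<\infty$, a subsequence of $w(\tau_n+s,y)$ converges in $C^1_{loc}(\R\times(\R^4\setminus0))$ to a stationary solution. By \eqref{morrey} and Fatou's lemma the limit is in $H^1_{loc}(\R^4)$. It is therefore a weak solution across the origin, and it is smooth by the Brezis--Kato theorem \cite{BK}. By \eqref{point} and (G2) it is constant. The set of limits is connected, so
\[
w(\tau)\to w_\infty\in\{0,\pm2^{-1/2}\}\quad\text{in }C^1_{loc}(\R^4\setminus0).
\]
If in addition $r_n\to0$, the same argument applies to
\begin{equation}\label{Wn}
W_n(s,y)=r_nw(\tau_n+r_n^2s,r_ny).
\end{equation}
Indeed $\partial_sW_n=\Delta W_n+W_n^3-\frac12r_n^2\Lambda W_n$, and $\partial_sW_n\to0$ in $L^2_{loc}$. The limits are smooth radial solutions of $\Delta W+W^3=0$, hence equal to $0$ or to some $\pm Q_\ell$.

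\step{3: Counting the bubbles.} The function $rQ(r)$ crosses the level $1$ transversally, upwards at $r_*=4-2\sqrt2$ and downwards at $4+2\sqrt2$. Also $r|w_\infty|<1$ on $(0,1]$. By Step 2, the roots of $r|w(\tau,r)|=1$ in $(0,1]$ tend to zero and are simple for large $\tau$. None can enter through $r=0$ or $r=1$, so their number is a constant $2J$.

Denote the upward crossings by $r_*\mu_1(\tau)<\dots<r_*\mu_J(\tau)$. They are continuous in $\tau$. By Step 2, the functions \eqref{Wn} with $r_n=\mu_j(\tau_n)$ converge to $\pm Q$, with a sign depending only on $j$. Consequently $\mu_j/\mu_{j+1}\to0$ and
\begin{equation}\label{slow}
\mu_j(\tau+s\mu_j(\tau)^2)/\mu_j(\tau)\to1\quad\text{uniformly for }|s|\le1.
\end{equation}
If $r_n\to0$ and $|\log(r_n/\mu_j(\tau_n))|\to\infty$ for every $j$, then $W_n\to0$, because a nonzero limit would produce another upward crossing.

\step{4: The core.} Put $\mu_1=1$ if $J=0$, and let $K(\tau)=\|w(\tau)\|_{L^\infty}$. We claim that $\mu_1K$ is bounded. Suppose $\mu_1(\tau_n)K(\tau_n)\to\infty$, and apply the usual doubling argument \cite{PQS}. As long as $K>2K(\tau_n)$ somewhere in $[\tau_n-K(\tau_n)^{-2},\tau_n]$, move $\tau_n$ there. The process stops after a total shift $o(\mu_1^2)$, so by \eqref{slow} we still have $\mu_1K\to\infty$.

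With $r_n=1/K(\tau_n)$, the functions $W_n$ are bounded by $2$ for $-1\le s\le0$. By \eqref{point}, $|W_n(0,\cdot)|$ attains its maximum $1$ in a fixed ball. Parabolic regularity gives a nonzero limit, hence an upward crossing at a scale $o(\mu_1)$. This contradiction proves the claim.

Since the blow-up is of type II, $J\ge1$. We may assume that the first bubble is positive. The claim, \eqref{point} and parabolic regularity give $\mu_1w(\tau,\mu_1\cdot)\to Q$ uniformly on $\R^4$. The implicit function theorem then yields a $C^1$ function $\mu=(1+o(1))\mu_1$ with $(\eps,\Phi_\mu)=0$, and $\mu\|\eps\|_{L^\infty}\to0$. Let $\nu=\mu_2$ if $J\ge2$ and $\nu=1$ if $J=1$. By Step 3,
\begin{equation}\label{neck}
\lim_{\theta\to0}\limsup_{\tau\to\infty}\sup_{r\le\theta\nu(\tau)}r|\eps(\tau,r)|=0.
\end{equation}

\step{5: The background vanishes at the origin.} Fix a small $\theta>0$. Take $t_n\to T$, with self-similar times $\tau_n$, and put
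\[
\ell_n=\theta\nu(\tau_n)\sqrt{T-t_n},\qquad v_n(t,x)=\ell_nv(t_n+\ell_n^2t,\ell_nx),\qquad-1\le t\le0.
\]
Away from $x=0$ we have $v_n\to U$ locally uniformly, where $U=\pm\theta Q(\theta x)$ if $J\ge2$, and $U=\theta w_\infty(1-\theta^2t)^{-1/2}$ if $J=1$. Write $v_n=Q_{\lambda_n(t)}+\eps_n$ for the rescaled decomposition. Then $\sup_t\lambda_n\to0$. By \eqref{neck}, Lemma \ref{ell} applies on $B_1$, and by \eqref{morrey}
\[
F_n(t)=\|\partial_tv_n\|_{L^2(B_1)}+|\eps_n(t,1)|
\]
is bounded in $L^2(-1,0)$. Let $0<\delta<\frac14$, and take $Z$ and $N$ at the scale $\lambda_n$. Then
\begin{align*}
\frac d{dt}(v_n,\chi_\delta Z)={}&(\eps_n,Z\Delta\chi_\delta+2\nabla Z\cdot\nabla\chi_\delta)+(N(\eps_n),\chi_\delta Z)\\
&+\lambda_n'(Q_{\lambda_n},\chi_\delta\partial_\lambda Z)+\lambda_n'(\eps_n,\chi_\delta\partial_\lambda Z).
\end{align*}
We integrate over $(-1,0)$ and let $n\to\infty$. The left side contributes $O(\delta)$, since $|v_n|\lesssim r^{-1}$. The terms on the right behave as follows.
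\begin{itemize}
\item The first tends to $-8\int_{\delta<r<2\delta}U\Delta(r^{-2}\chi_\delta)=-16U(t,0)+O(\delta^2)$.
\item The second is $O(\delta|\log\delta|F_n^2)$, by $|N(\eps_n)|\lesssim\eps_n^2/r$ and Lemma \ref{ell}.
\item The third is $\lambda_n'$ times a bounded function of $\lambda_n$, so its integral is $O(\sup_t\lambda_n)$.
\item The fourth is $O(\lambda_n|\log\lambda_n|^2F_n^2)$ by Lemma \ref{ell}.
\end{itemize}
Letting $\delta\to0$ gives $\int_{-1}^0U(t,0)\,dt=0$. Hence $J=1$ and $w_\infty=0$. The remaining assertion follows from \eqref{neck} and \eqref{point}.
\end{proof}

\section{THE TRAPPED REGIME}\label{s3}

\subsection{Modulation theory}
Let $w$ be a smooth radial solution of \eqref{w}, bounded with its spatial derivatives on compact time intervals. We say that $w$ is \emph{$\eta$-trapped} on an interval if there, with $\mu\in C^1$,
\begin{equation}\label{trap}
w=Q_\mu+\eps,\qquad(\eps,\Phi_\mu)=0,\qquad0<\mu\le\eta,\qquad|\eps|\le\eta(r^{-1}+r^{1/2}).
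\end{equation}
Throughout, $\eta$ is smaller than a universal constant. Since $AQ_\mu=Q_\mu^3+\frac\mu2Z$, equation \eqref{w} reads
\begin{equation}\label{epseq}
(A-3Q_\mu^2)\eps=-w_\tau-\tfrac\mu2Z+N(\eps).
\end{equation}
Direct computation with \eqref{lag} gives
\begin{equation}\label{int}
\begin{gathered}
\|Z\|^2=64|\log\mu|+O(1),\qquad\langle Q_\mu,Z\rangle=-64\mu|\log\mu|+O(\mu),\\
\|Q_\mu\|\asymp\mu|\log\mu|^{1/2},\qquad\langle\phi_j,Z\rangle=-16+O_j(\mu).
\end{gathered}
\end{equation}
We measure the solution by
\[
X=\|\eps\|+\mu|\log\mu|^{1/2},\qquad Y=X+\|w_\tau\|,\qquad\cE=E_\rho(w)-E(Q),\qquad b=\mu^{-2}(\eps,\Psi_\mu).
\]
Note that $\cE'=-\|w_\tau\|^2$. We use Lemma \ref{sob} without further comment.

\begin{lem}\label{static}
If $w$ is $\eta$-trapped, then
\begin{gather}
\|\eps\|_2+\|Q_\mu^2\eps\|+\|Q_\mu\eps^2\|+\|\eps^3\|+|\mu_\tau|\lesssim Y,\label{H2}\\
\int_{B_1}\eps^2r^{-3}+\langle|N(\eps)|,r^{-2}\rangle\lesssim Y^2,\label{quad}\\
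|\cE|\lesssim XY,\qquad C^{-1}\|\eps\|_1^2\le\cE+C(X^2+b^2),\label{energy}\\
|b|\lesssim\min(\eta,\mu Y),\qquad|(b^2)_\tau|\lesssim Y^2,\label{b}\\
\mu\lesssim\|w\|\lesssim X\lesssim\|w\|+\mu^{1/2}\|\eps\|_1,\qquad Y\lesssim\|w\|+\|w_\tau\|.\label{Xw}
\end{gather}
\end{lem}

\begin{proof}
\step{1: Elliptic bounds.} Since $\Delta w+w^3=w_\tau+\frac12\Lambda w$, Lemma \ref{ell} applies with $F\lesssim Y+\|\eps\|_1$. For $r\ge1$ we have $Q_\mu^2+Q_\mu|\eps|+\eps^2\lesssim r$. Using \eqref{epseq}, we find that the left side of \eqref{H2} is $O(Y+\|\eps\|_1)$. The inequality $\|\eps\|_1^2\le\|\eps\|\|\eps\|_2$ now gives \eqref{H2} and $F\lesssim Y$. Estimate \eqref{quad} follows from the pointwise bound in Lemma \ref{ell}, because $|N(\eps)|\lesssim\eps^2(r^{-1}+r^{1/2})$.

\step{2: Energy.} We have $E_\rho(Q_\mu)-E(Q)=O(\mu^2|\log\mu|)$, and the term of $\cE$ linear in $\eps$ is $\frac\mu2\langle Z,\eps\rangle$. Therefore
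\begin{equation}\label{expand}
\cE=\tfrac12\langle(A-3Q_\mu^2)\eps,\eps\rangle-\langle Q_\mu\eps^2+\tfrac14\eps^3,\eps\rangle+O(X^2).
\end{equation}
With \eqref{H2} this gives $|\cE|\lesssim XY$. The middle term is also $O(\eta\|\eps\|_1^2)$, since $Q_\mu|\eps|+\eps^2\lesssim\eta(r^{-2}+r)$.

Now apply Lemma \ref{coer}, at scale $\mu$, to $f=\eps\sqrt\rho$. As $\Phi$ and $\Psi$ have compact support, $\mu^{-2}(f,\Phi_\mu)$ and $\mu^{-2}(f,\Psi_\mu)-b$ are $O(\mu^2\|\eps\|_1)$. By \eqref{conj} we obtain the second inequality in \eqref{energy}.

\step{3: The remaining bounds.} The bounds on $b$ follow from \eqref{trap} and from $\|Q_\mu^2\eps\|\lesssim Y$. Differentiating $b=(\mu w(\tau,\mu\,\cdot)-Q,\Psi)$ gives $|b_\tau|\lesssim\mu^{-1}(\|w_\tau\|+|\mu_\tau|)$, and \eqref{b} follows.

On $B_\mu$ the bubble dominates $\eps$, so $\mu\lesssim\|w\|$. On $B_{\sqrt\mu}$, the $L^2$ norm of $Q_\mu$ is comparable to $\mu|\log\mu|^{1/2}$, while that of $\eps$ is $O(\mu^{1/2}\|\eps\|_1)$. Together with \eqref{H2} this proves \eqref{Xw}.
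\end{proof}

\subsection{Modulation equations}
Define
\[
a_j=\frac{\langle w,\phi_j\rangle}{\|\phi_j\|^2},\qquad\Theta=\langle w,Z\rangle-G(\mu),
\]
where $G(0)=0$ and $G'(\mu)=\langle Q_\mu,\partial_\mu Z\rangle=O(1)$. By \eqref{int},
\begin{equation}\label{Theta}
\Theta=\langle\eps,Z\rangle-64\mu|\log\mu|+O(\mu).
\end{equation}

\begin{lem}[Modulation equations]\label{mod}
If $w$ is $\eta$-trapped, then
\begin{gather}
\|w^3\|_{-3}\lesssim\mu+\eta\|\eps\|_1,\label{source}\\
|a_j'+(j+\tfrac12)a_j-2\mu|\lesssim_j(\mu+\|\eps\|_1)^{3/2},\label{aj}\\
|\Theta'-\tfrac12\Theta|\lesssim\mu+Y^2.\label{Thetaeq}
\end{gather}
\end{lem}

\begin{proof}
We have $\int_{B_1}|w|^3\lesssim\mu+\eta^2\langle|\eps|,r^{-2}\rangle$. For $r\ge1$ we have $|w|^3\lesssim\mu^3+\eta^2r|\eps|$. These bounds give \eqref{source} by duality.

Next, $\langle Q_\mu^3,\phi_j\rangle=16(j+1)\mu+O(\mu^2)$, and
\[
|w^3-Q_\mu^3|\lesssim Q_\mu^2|\eps|+|\eps|^{3/2}(r^{-3/2}+r^{3/4}).
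\]
H\"older's inequality and \eqref{lag} give \eqref{aj}.

Finally, $(A-3Q_\mu^2)Z=\frac12\Lambda Z=-\frac12(Z+\mu\partial_\mu Z)$. Hence by \eqref{epseq}
\[
\Theta'=\tfrac12\langle\eps,Z\rangle-\tfrac\mu2\|Z\|^2+(\mu_\tau+\tfrac\mu2)\langle\eps,\partial_\mu Z\rangle+\langle N(\eps),Z\rangle.
\]
The first two terms equal $\frac12\Theta+O(\mu)$. Since $|\langle\eps,\partial_\mu Z\rangle|\lesssim\|\eps\|_1$, the last two are $O(Y^2)$ by \eqref{H2} and \eqref{quad}.
\end{proof}

Suppose that $\Theta(\tau_1)=0$, or that $\tau_1=\infty$ and $\Theta$ is bounded. Then \eqref{Thetaeq} gives
\begin{equation}\label{future}
|\Theta(\tau)|\lesssim\int_\tau^{\tau_1}e^{-(\sigma-\tau)/2}(\mu+Y^2)(\sigma)\,d\sigma.
\end{equation}

\subsection{Selection of one mode}
Fix $\gamma\ge0$. Fix $0<\kappa\le\frac18$ such that $|j+\frac12-\gamma|\ge2\kappa$ whenever $j+\frac12\ne\gamma$. If $\gamma=k+\frac12$ for an integer $k\ge0$, put $a=a_k$ and $\phi=\phi_k$. Otherwise put $a=0$ and $\phi=0$. Let $\Pi$ be the orthogonal projection onto the modes with $j+\frac12>\gamma$.

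\begin{prop}\label{key}
Let $w$ be $\eta$-trapped between $\tau_0$ and $\tau_1\le\infty$. Let $m>0$ be a locally Lipschitz function with
\[
|m'/m+\gamma|\le\kappa,\qquad X\le m\le e^{-1/\eta},\qquad\cE(\tau_0)\le Km(\tau_0)^2.
\]
Assume one of the following:
\begin{itemize}
\item[(a)] $\tau_1=\infty$ and $\cE\ge0$;
\item[(b)] $\tau_1<\infty$, $\gamma=k+\frac12$, and $a_0,\dots,a_{k-1},\Theta,b$ vanish at $\tau_1$.
\end{itemize}
Then, with constants depending only on $\gamma,\kappa,K$,
\begin{gather}
\cE+b^2+\|\eps\|_1^2\lesssim m^2,\qquad\mu\lesssim\eta m,\label{key1}\\
\|\eps-a\phi\|+\mu|\log\mu|^{1/2}+\big|a+4\mu|\log\mu|\big|\lesssim\omega^{1/8}m,\label{key2}
\end{gather}
where
\[
\omega(\tau)=\eta^{1/2}+e^{-\kappa(\tau-\tau_0)}\frac{\|\Pi w(\tau_0)\|}{m(\tau_0)}.
\]
\end{prop}

\begin{proof}
\step{1: Energy and dissipation.} By \eqref{energy}, $\cE\le Cm(m+\|w_\tau\|)$. So wherever $\cE\ge K'm^2$ with $K'\ge2C$, we have $-\cE'\ge K'\cE/4C^2$. For $K'$ large, $\cE/m^2$ decreases there. Hence $\cE\lesssim m^2$.

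In case (b), $m$ is decreasing, and \eqref{energy} gives $\cE(\tau_1)\ge-Cm(\tau_1)^2$. Thus in both cases $\int_\tau^{\tau_1}\|w_\tau\|^2\lesssim m(\tau)^2$, and so
\[
\int_\tau^{\tau_1}e^{-(\sigma-\tau)/2}Y^2\,d\sigma\lesssim m(\tau)^2.
\]
Now \eqref{b} yields $b^2\lesssim m^2$: we average over $[\tau,\tau+1]$ if $\tau+1\le\tau_1$, and use $b(\tau_1)=0$ otherwise. By \eqref{energy}, $\|\eps\|_1\lesssim m$.

\step{2: The scale.} Since $\mu\le m$, we have $|\log\mu|\ge1/\eta$, and so $\mu\le\eta^{1/2}m$. By \eqref{future}, $|\Theta|\lesssim\eta^{1/2}m$. Then \eqref{Theta} gives $\mu|\log\mu|\lesssim m$. Therefore $\mu\lesssim\eta m$ and $\mu|\log\mu|^{1/2}\lesssim\eta^{1/2}m$.

\step{3: The other modes.} By \eqref{source}, $\|w^3\|_{-3}\lesssim\eta m$. Duhamel's formula from $\tau_0$ gives
\[
\|\Pi w(\tau)\|_{-3}\lesssim e^{-(\gamma+2\kappa)(\tau-\tau_0)}\|\Pi w(\tau_0)\|+\eta\int_{\tau_0}^\tau e^{-(\gamma+2\kappa)(\tau-\sigma)}m(\sigma)\,d\sigma\lesssim\omega m(\tau).
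\]
If $j+\frac12<\gamma$, then $e^{(j+1/2)\sigma}a_j(\sigma)\to0$ as $\sigma\to\tau_1$ in both cases. Integrating backward, we get
\[
|a_j(\tau)|\lesssim\eta\int_\tau^{\tau_1}e^{(\gamma-2\kappa)(\sigma-\tau)}m(\sigma)\,d\sigma\lesssim\eta m(\tau).
\]
With the bound on $\|Q_\mu\|$ from Step 2, this shows $\|\eps-a\phi\|_{-3}\lesssim\omega m$. Also $\|\eps-a\phi\|_1\lesssim m$. Interpolation gives $\|\eps-a\phi\|\lesssim\omega^{1/4}m$, and then $|\langle\eps-a\phi,Z\rangle|\lesssim\omega^{1/8}m$. Finally, by \eqref{int} and \eqref{Theta},
\[
16\big(a+4\mu|\log\mu|\big)=\langle\eps-a\phi,Z\rangle-\Theta+O(\mu).
\]
This proves \eqref{key2}.
\end{proof}

\section{LYAPOUNOV MONOTONICITY AND PROOF OF THEOREM \ref{thm1}}\label{s4}

In this section $v$ is the solution of Theorem \ref{thm1}, with the sign chosen as in Proposition \ref{one}, and $\tau$ is large. For every $\eta>0$, $w$ is eventually $\eta$-trapped. In particular $X\to0$ and $b\to0$. Since $\cE$ is monotone and $\liminf\|w_\tau\|=0$, \eqref{energy} shows that
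\[
\cE(\tau)=\int_\tau^\infty\|w_\tau\|^2\,d\sigma\ge0,\qquad\|\eps\|_1\to0.
\]
Hence $\Theta$ is bounded, and \eqref{future} holds with $\tau_1=\infty$.

\subsection{The outer region}
For small $x_0\ne0$ set
\[
\tau_0=-\log|x_0|^2,\qquad\rho_\tau=\rho(\cdot-x_0e^{\tau/2}),\qquad g(\tau)=e^{\tau/2}\int|w|\rho_\tau.
\]
The quantity $\frac18e^{\tau/2}\int w\rho_\tau$ is the value of $e^{(T-t)\Delta}v(t)$ at $x_0$. By the equation and Kato's inequality,
\begin{equation}\label{kato}
\frac d{d\tau}\Big(e^{\tau/2}\int w\rho_\tau\Big)=e^{\tau/2}\int w^3\rho_\tau,\qquad g'\le e^{\tau/2}\int|w|^3\rho_\tau.
\end{equation}
Let $V(\tau)$ be the supremum of $w^2$ over $1\le r\le\delta e^{\tau/2}$. For $|x_0|\le\delta/2$ and $\tau\ge\tau_0$, splitting the integral at $r=1$ and $r=\delta e^{\tau/2}$ gives
\begin{equation}\label{split}
e^{\tau/2}\int|w|^3\rho_\tau\le Vg+Ce^{\tau/2}\Big(\exp\big(-\tfrac18e^{\tau-\tau_0}\big)\int_{B_1}|w|^3+\exp\big(-\tfrac1{32}\delta^2e^\tau\big)\Big).
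\end{equation}
By Cauchy--Schwarz, $g(\tau_0)\lesssim e^{\tau_0/2}\|w(\tau_0)\|$.

\begin{lem}\label{outer}
If $X\lesssim e^{-\tau/3}$, there is $\delta>0$ such that $|w|\lesssim e^{-\tau/20}$ for $1\le r\le\delta e^{\tau/2}$. Consequently $|w|\lesssim e^{-\tau/20}r^{1/2}$ for all $r\ge1$.
\end{lem}

\begin{proof}
The function $w$ is bounded in $H^1(B_1)$, and outside $B_1$ both $w$ and $\nabla w$ tend to zero boundedly. So for $|z|=R$ large,
\[
\limsup_{\tau\to\infty}E_\rho(w(\tau,z+\cdot))\lesssim e^{-(R-1)^2/4}.
\]
Apply (G1) with center $(T,x_0)$, starting from the time at which $|x_0|e^{\tau/2}=R$. If $R$ is large and $x_0$ is small, then $\|w(\tau,x_0e^{\tau/2}+\cdot)\|$ is small at all later times. Now $w$ is uniformly Lipschitz for $r\ge\frac12$, and it tends to zero on $1\le r\le R$. Hence $V\le\frac14$ if $\delta$ is small enough.

On $B_1$ we have $|\eps|^3\lesssim|\eps|^{9/10}r^{-21/10}$, so H\"older's inequality gives $\int_{B_1}|w|^3\lesssim X^{9/10}$. By \eqref{kato} and \eqref{split}, $g'\le\frac14g+Ce^{\tau/5}$. Since $g(\tau_0)\lesssim e^{\tau_0/6}$, we get $g\lesssim e^{\tau/4}$. Thus $\int|w|\rho_\tau\lesssim e^{-\tau/4}$, uniformly in $x_0$. The Lipschitz bound turns this into $|w(\tau,x_0e^{\tau/2})|\lesssim e^{-\tau/20}$. This is the first assertion, with $\delta/2$ in place of $\delta$. The second follows because $w$ is bounded for $r\ge1$.
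\end{proof}

\subsection{Lyapounov monotonicity}

\begin{prop}[Finite order]\label{finite}
The exponent $\gamma=\liminf_{\tau\to\infty}\tau^{-1}|\log X(\tau)|$ is finite.
\end{prop}

\begin{proof}
Suppose not. Put $I=\|w\|^2>0$ and $h=-\log I$. Then $h/\tau\to\infty$, and Lemma \ref{outer} applies.

\step{1: The frequency.} Define
\[
S=w^3\mathbf 1_{r>1},\qquad\cE_0=\cE+\tfrac14\langle S,w\rangle,\qquad n=1+\frac{2\cE_0}I,\qquad d=w_\tau-S+(n-1)w.
\]
Since $0\le\langle S,w\rangle\lesssim I$, we have $n\ge1$ and $nI\asymp I+\cE$. From \eqref{w},
\[
\cE_0'=-\langle w_\tau-S,w_\tau\rangle,\qquad\langle d,w\rangle=\cR:=\frac12\Big(\int_{B_1}w^4\rho-\int Q^4\Big).
\]
It follows that $n'=-2\langle d,w_\tau\rangle/I$. Hence
\begin{equation}\label{nh}
n'=\frac2I\big(-\|d\|^2+(n-1)\cR-\langle S,d\rangle\big),\qquad h'=2n-\frac{2\cR}I+O(1).
\end{equation}

For $\sigma\ge\tau$ we have
\begin{equation}\label{growth}
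\|w(\sigma)\|\le\|w(\tau)\|+\sqrt{(\sigma-\tau)\cE(\tau)}.
\end{equation}
By \eqref{Xw}, therefore,
\begin{equation}\label{Yfuture}
\int_\tau^\infty e^{-(\sigma-\tau)/2}Y^2\,d\sigma\lesssim nI.
\end{equation}
Here and below $n$, $I$ and $h$ are evaluated at $\tau$. By \eqref{b}, $b^2\lesssim nI$. Then \eqref{energy}, \eqref{Xw} and Lemma \ref{outer} give
\begin{equation}\label{basic}
\|\eps\|_1^2\lesssim nI,\quad X^2\lesssim I(1+n\sqrt I),\quad\|S\|^2\lesssim e^{-\tau/5}nI,\quad Y\lesssim\|d\|+n\sqrt I.
\end{equation}

\step{2: There are arbitrarily large times with $n\le h^{4/3}$.} Otherwise, for large $\tau$, we have $\cE\asymp nI$ and $I\le\cE<1$. So $\cE\gtrsim Ih^{4/3}\ge I|\log\cE|^{4/3}$. By \eqref{basic},
\[
X^2\lesssim I+\sqrt I\,\cE\lesssim\cE|\log\cE|^{-4/3}.
\]
As $\cE\lesssim X^2+X\|w_\tau\|$, we get $-\cE'=\|w_\tau\|^2\gtrsim\cE|\log\cE|^{4/3}$. Then $\cE$ vanishes in finite time, which contradicts $\cE\ge I>0$.

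\step{3: The scale is small.} In this step and the next, $\tau$ is a large time at which
\begin{equation}\label{thr}
n\le6h^{4/3}.
\end{equation}
Then $X\lesssim\sqrt I$ by \eqref{basic}, and $|\log\mu|\gtrsim h$. For $\sigma\ge\tau$, by considering separately the cases $\mu(\sigma)\le I^{1/4}$ and $\mu(\sigma)>I^{1/4}$, we see that
\[
\mu(\sigma)\lesssim h^{-1/2}Y(\sigma)+I^{-1/4}Y(\sigma)^2.
\]
So \eqref{future} and \eqref{Yfuture} give
\[
|\Theta(\tau)|\lesssim\sqrt{nI/h}+nI^{3/4}\lesssim h^{1/6}\sqrt I.
\]
Moreover
\[
|\langle\eps,Z\rangle|\lesssim\|\eps\|^{1/2}\|\eps\|_1^{1/2}\lesssim n^{1/4}\sqrt I\lesssim h^{1/3}\sqrt I.
\]
By \eqref{Theta} we conclude that
\begin{equation}\label{musmall}
\mu\lesssim h^{-2/3}\sqrt I.
\end{equation}

\step{4: Estimate of $\cR$.} We expand $w^4$ on $B_1$. Using $Q_\mu^2\lesssim\mu r^{-3}$ and \eqref{quad}, we find
\[
\cR=2\langle\eps,Q_\mu^3\rangle+O\big(\mu^2+\mu Y^2+\|\eps\|_1^4\big).
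\]
The identity $H(Q^2)=-Q^3$ gives $(A-3Q_\mu^2)(\mu Q_\mu^2)=-Q_\mu^3+O(\mu Q_\mu^2)$. We test \eqref{epseq} against $\mu Q_\mu^2$, and use \eqref{quad} and $\langle|Z|,Q_\mu^2\rangle\lesssim1$. This yields
\[
\langle\eps,Q_\mu^3\rangle=\mu\langle w_\tau,Q_\mu^2\rangle+O(\mu^2+\mu Y^2).
\]
Now substitute $w_\tau=d+S-(n-1)w$. Since $\|Q_\mu^2\|\lesssim1$ and $\langle|w|+|S|,Q_\mu^2\rangle\lesssim\mu$,
\[
|\cR|\lesssim\mu\|d\|+n\mu^2+\mu Y^2+n^2I^2.
\]
Let $D=\|d\|^2/(nI)$. By \eqref{basic} and \eqref{musmall},
\[
|\cR|/I\lesssim h^{-2/3}\sqrt{nD}+h^{-4/3}n+n\sqrt I\,(D+n).
\]
Under \eqref{thr} we have $n\sqrt I=o(h^{-4/3})$. Hence $|\cR|/I\le\frac14D+Ch^{-4/3}n$. Inserting this in \eqref{nh}, we obtain
\begin{equation}\label{ode}
(\log n)'\le-D+Ch^{-4/3}n+Ce^{-\tau/5},\qquad|h'-2n|\le n+D+C.
\end{equation}
Since $\frac54<\frac43$ and $h\ge\tau$, these inequalities give, for large $\tau$,
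\begin{equation}\label{lyap}
\frac d{d\tau}\big(\log n+h^{-1/4}\big)\le-\tfrac12D+C\tau^{-5/4}.
\end{equation}

\step{5: Conclusion.} By Step 2, choose a large $\tau_2$ with $n(\tau_2)\le h_2^{4/3}$, where $h_2=h(\tau_2)$. Then $h\ge h_2/2$ at all later times. For $\tau\le\tau_2+h_2$ this follows from \eqref{growth}, and afterwards from $h\ge\tau$.

As long as \eqref{thr} holds, \eqref{lyap} gives $n\le2n(\tau_2)\le2^{7/3}h^{4/3}$, and $2^{7/3}<6$. So \eqref{thr} holds for all $\tau\ge\tau_2$. Therefore $n$ is bounded and $\int^\infty D<\infty$. By \eqref{ode}, $h\lesssim\tau$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Let $\gamma$ be as in Proposition \ref{finite}, and take the corresponding $\kappa$, $a$ and $\phi$ from Section \ref{s3}.

\step{1: One mode dominates.} Fix a large $\tau_*$ and set
\[
M(\tau)=\sup_{\sigma\ge\tau_*}e^{-\kappa|\tau-\sigma|+\gamma\sigma}X(\sigma),\qquad m=e^{-\gamma\tau}M.
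\]
By the definition of $\gamma$, we have $M\lesssim_\theta e^{\theta\tau}$ for every $\theta>0$, and the supremum is attained at some $\sigma(\tau)$. The function $\log M$ is $\kappa$-Lipschitz, $X\le m$, and $m\to0$. (If $\gamma=0$, the last fact follows from $X\to0$.)

We claim that $\sigma(\tau)\to\infty$. Otherwise $M(\tau_n)\lesssim e^{-\kappa\tau_n}$ along a sequence $\tau_n\to\infty$. This forces $X(\sigma)\lesssim e^{-(\gamma+\kappa)\sigma}$ for all $\sigma$, contrary to the definition of $\gamma$.

A first application of Proposition \ref{key}(a) gives $\cE\le Km^2$ for all large $\tau$, with a fixed $K$. We may then apply it on $[\tau/2,\infty)$, with $\eta\to0$ as $\tau\to\infty$. Put $B=\|\phi\|e^{\gamma\tau}|a|$. From \eqref{key1}, \eqref{key2} and \eqref{aj} we obtain
\begin{equation}\label{B}
e^{\gamma\tau}X=B+o(M),\qquad|B'|=o(M).
\end{equation}
In particular $B\le(1+o(1))M$.

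Let $\sigma=\sigma(\tau)$. Then $M(\sigma)=e^{\gamma\sigma}X(\sigma)$, and $M(\sigma')=e^{-\kappa|\sigma'-\sigma|}M(\sigma)$ for $\sigma'$ between $\sigma$ and $\tau$. By \eqref{B},
\[
B(\sigma')=(1+o(1))M(\sigma)\qquad\text{for }|\sigma'-\sigma|\le1.
\]
Hence $\phi\ne0$, that is, $\gamma=k+\frac12$ for an integer $k\ge0$. If $|\tau-\sigma|\ge1$, then at the point $\sigma'$ at distance $1$ from $\sigma$ towards $\tau$ we would have $B=(e^\kappa+o(1))M$, which is impossible. So $|\tau-\sigma|<1$, and $B(\tau)=(1+o(1))M(\tau)$. We conclude that
\[
m\asymp|a|,\qquad\log|a|=-\gamma\tau+o(\tau).
\]

\step{2: The rate.} Now $X+\|\eps\|_1\lesssim m\lesssim e^{-\tau/3}$. By Lemmas \ref{outer} and \ref{sob}, Proposition \ref{key} applies on $[\tau/2,\infty)$ with $\eta=7/\tau$. Thus $\omega(\tau)\lesssim\tau^{-1/2}$, and
\begin{equation}\label{amu}
a=-4\mu|\log\mu|\big(1+O(\tau^{-1/16})\big),\qquad\|w-a\phi_k\|=o(|a|).
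\end{equation}
Inserting this in \eqref{aj} gives
\[
(\log|a|)'=-\gamma-\frac{1+O(\tau^{-1/16})}{2|\log\mu|}+O(e^{-\tau/6}).
\]
Since $|\log\mu|=\gamma\tau+o(\tau)$, one integration gives $\log|a|=-\gamma\tau+O(\log\tau)$. By \eqref{amu}, $|\log\mu|=\gamma\tau+O(\log\tau)$. Therefore
\[
(\log|a|)'=-\gamma-\frac1{2\gamma\tau}+O(\tau^{-17/16}),
\]
and the error is integrable. So there is $c>0$ such that
\begin{equation}\label{final}
a=-(4\gamma c+o(1))\,e^{-\gamma\tau}\tau^{-\frac1{2\gamma}},\qquad\mu=(c+o(1))\,e^{-\gamma\tau}\tau^{-1-\frac1{2\gamma}}.
\end{equation}
Put $L=k+1$, so that $2\gamma=2L-1$. Then $\sqrt{T-t}\,\mu=(1+o(1))\lambda(t)$, with $\lambda$ as in \eqref{rate}. The uniform convergence to $Q$ follows from Proposition \ref{one}.

\step{3: The final profile.} By Lemma \ref{outer} and (G3), $v$ is bounded near $(T,x_0)$ for all small $x_0\ne0$. Hence it extends continuously to $t=T$ there. By \eqref{point}, it follows that
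\[
\tfrac18e^{\tau/2}\int w\rho_\tau\to v^*(x_0)\qquad\text{as }\tau\to\infty.
\]
Let $g_0=e^{\tau_0/2}|a(\tau_0)|$, where $\tau_0=-\log|x_0|^2$. In \eqref{split} we now have $V\lesssim e^{-\tau/10}$ and $\int_{B_1}|w|^3\lesssim\mu+\|\eps\|_1^3\lesssim|a|/\tau$. By \eqref{final}, the last term of \eqref{split} has integral $o(g_0)$ over $[\tau_0,\infty)$ as $x_0\to0$. Gronwall's lemma gives $g\lesssim g_0$. So the whole right side of \eqref{split} has integral $o(g_0)$. By \eqref{kato} and \eqref{amu},
\[
v^*(x_0)=e^{\tau_0/2}a(\tau_0)\Big(\frac18\int\phi_k\,\rho_{\tau_0}+o(1)\Big).
\]
The function $(T-t)^k\phi_k(x/\sqrt{T-t})$ is a polynomial solution of the heat equation, equal to $(-|x|^2/4)^k/k!$ at $t=T$. Hence $\frac18\int\phi_k\rho_{\tau_0}=(-1)^k/(4^kk!)$. With \eqref{final} this is \eqref{profile}.\qed

\section{CLOSING THE BOOTSTRAP AND PROOF OF THEOREM \ref{thm2}}\label{s5}

Fix $L=k+1$, $\gamma=k+\frac12$ and $\kappa=\frac18$. We use self-similar variables centered at $(1,0)$, so that $w(0)=v_0$. We choose, in this order, a constant $C_*$ depending only on $L$, a small $\eta$, a large $R$ and a small $\alpha>0$. The symbol $o(\alpha)$ denotes a quantity that is an arbitrarily small multiple of $\alpha$ when $R$ is large and then $\alpha$ is small.

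\subsection{The initial data}
There is a radial $\tilde\Psi\in C_c^\infty$ with
\[
(\tilde\Psi,\Phi)=0,\qquad(H\tilde\Psi,\tilde\Psi)<0,\qquad(\tilde\Psi,\Psi)=1.
\]
Indeed, $(Hf,f)=-2\int Q^4$ for every $f=Q+s\Lambda Q$. Choose $s$ so that $(f,\Phi)=0$, and cut $f$ off far away. By Lemma \ref{coer} the result is not orthogonal to $\Psi$, so it can be normalized.

Let $B_{R_0}$ contain the supports of $\Phi$ and $\Psi$. The parameter $p=(\alpha_0,\dots,\alpha_{k-1},\xi,\beta)$ ranges over the box
\[
\mathbb D=\big\{|\alpha_j|<\alpha/2L,\ \ |\xi|<\alpha/2,\ \ |\beta|<C_*\alpha\big\}\subset\R^{L+1}.
\]
Put $\alpha_k=-\alpha$, and let $\mu_0$ be the small root of $4\mu_0|\log\mu_0|=\alpha+\xi$. Define
\[
v_0=\chi_RQ_{\mu_0}+(\chi_R-\chi_{R_0\mu_0})\sum_{j\le k}\alpha_j\phi_j+\beta\tilde\Psi_{\mu_0}\in C_c^\infty.
\]
Then $\eps_0=v_0-Q_{\mu_0}$ is orthogonal to $\Phi_{\mu_0}$, $b(0)=\beta$, and $\|\nabla\eps_0\|_{L^2}\le C_R\alpha$. Moreover
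\begin{equation}\label{data}
\Big\|\eps_0-\beta\tilde\Psi_{\mu_0}-\sum_{j\le k}\alpha_j\phi_j\Big\|_1+\|\beta\tilde\Psi_{\mu_0}\|+\|Q_{\mu_0}\|=o(\alpha).
\end{equation}
By \eqref{expand} and the sign of $(H\tilde\Psi,\tilde\Psi)$,
\begin{equation}\label{E0}
\cE(0)\le C\alpha^2-C^{-1}\beta^2,\qquad E(v_0)\le E(Q)+C_R\alpha^2,
\end{equation}
where $C$ depends only on $L$.

If a radial function is $\eta$-close in $\dot H^1$ to the family $\{Q_\mu\}$, the implicit function theorem gives a unique decomposition $Q_\mu+\eps$ with $(\eps,\Phi_\mu)=0$ and $\eps$ small in $\dot H^1$. This decomposition depends smoothly on the function.

We call $(p,\tau_1)\in\mathbb D\times[0,\infty)$ \emph{admissible} if the solution exists on $[0,\tau_1]$ and has there such a decomposition with
\begin{equation}\label{boot}
\|\nabla\eps\|_{L^2}<\eta,\qquad a<0,\qquad|a'/a+\gamma|<\tfrac18,\qquad X<m:=2\|\phi_k\||a|.
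\end{equation}
The admissible pairs form a relatively open set, on which
\[
\mathcal F(p,\tau_1)=(a_0,\dots,a_{k-1},\Theta,b)(\tau_1)\in\R^{L+1}
\]
is continuous. Under \eqref{boot}, $m$ is decreasing and $m\lesssim\alpha$. By continuity $\mu\lesssim\alpha$. Since $r|\eps|\le\|\nabla\eps\|_{L^2}$, the solution is $\eta$-trapped.

By \eqref{data} and \eqref{aj}, every $(p,0)$ is admissible. By \eqref{int} and \eqref{Theta},
\[
\mathcal F(p,0)=\Big(\alpha_0,\dots,\alpha_{k-1},\,-16\Big(\xi+\sum_{j<k}\alpha_j\Big),\,\beta\Big)+o(\alpha).
\]
Thus $\mathcal F(\cdot,0)$ has Brouwer degree $\pm1$ on $\mathbb D$.

\subsection{Closing the bootstrap}

\begin{prop}[Improved control]\label{improved}
Let $(p,\tau_1)$ be an admissible zero of $\mathcal F$. Then $p\in\frac12\overline{\mathbb D}$, and on $[0,\tau_1]$
\[
\|\nabla\eps\|_{L^2}\le\tfrac\eta2,\quad|a'/a+\gamma|\le\tfrac1{16},\quad X\le\tfrac34m,\quad2\le\frac{|a|}{\mu|\log\mu|}\le8,\quad|b|\lesssim m.
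\]
\end{prop}

\begin{proof}
Since $b(\tau_1)=0$, \eqref{energy} gives $\cE(0)\ge\cE(\tau_1)\ge-C\alpha^2$, with $C$ depending only on $L$. By \eqref{E0}, $|\beta|\le\frac12C_*\alpha$ for a suitable $C_*$.

By \eqref{E0} again, Proposition \ref{key}(b) applies with $K$ depending only on $L$. By \eqref{data}, $\omega\le2\eta^{1/2}$. For small $\eta$, \eqref{key2} gives the bounds on $X$ and $|a|/(\mu|\log\mu|)$. At $\tau=0$, together with \eqref{data}, it gives those on $\alpha_j$ and $\xi$. The bounds on $b$ and $a'/a$ follow from \eqref{key1} and \eqref{aj}.

Finally, $E$ is scale invariant and decreases along the flow. By Lemma \ref{coer} and the Sobolev inequality,
\begin{equation}\label{Ecoer}
C^{-1}\|\nabla\eps\|_{L^2}^2-Cb^2\le E(w(\tau))-E(Q)\le C_R\alpha^2.
\end{equation}
Hence $\|\nabla\eps\|_{L^2}\le C_R\alpha\le\eta/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\step{1: Compactness.} Consider admissible zeros with $\tau_1\le\bar\tau$. By Proposition \ref{improved}, $|a|$, and hence $\mu$, is bounded below by a positive constant depending on $\bar\tau$ and $\alpha$. So $v^2\le C(\bar\tau,\alpha)+2\eta^2|x|^{-2}$. Multiplying \eqref{eq} by $v^5$ and using Hardy's inequality, we get a uniform bound on $\|v\|_{L^6}$.

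This norm is subcritical, so the solutions are uniformly bounded on a slightly longer time interval \cite[Section 15]{QS}. By continuous dependence, a limit of such zeros is a zero that satisfies the bounds of Proposition \ref{improved}, and it is therefore admissible. Thus the admissible zeros with $\tau_1\le\bar\tau$ form a compact set.

\step{2: Degree.} By the homotopy invariance of the degree on varying domains, $\mathcal F(\cdot,\tau_1)$ has degree $\pm1$ on its admissible set for every $\tau_1$. Choose a zero $p_n$ for $\tau_1=n$, and let $p$ be a limit point of $(p_n)$. The uniform bounds of Step 1 hold on each fixed interval $[0,\bar\tau]$. So the solution with parameter $p$ exists for all $\tau$ and satisfies the bounds of Proposition \ref{improved}. In particular
\[
\limsup_{\tau\to\infty}\big|\tau^{-1}\log\mu+\gamma\big|\le\tfrac1{16}.
\]
Hence $v$ has a type II blow-up at $T=1$. Since $r|\eps|\le\eta$, the bubble of Proposition \ref{one} is positive and has a scale comparable to $\mu$. So Theorem \ref{thm1} holds with $\iota=1$ and an integer within $\frac1{16}$ of $L$. This integer is $L$.

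\step{3: Energy and convergence.} The energy strictly decreases, and $b\to0$. So \eqref{Ecoer} gives $E(Q)<E(v_0)\le E(Q)+C_R\alpha^2$, and $C_R\alpha^2<\alpha^*$ for small $\alpha$.

For \eqref{H1conv} we use Aryan's theorem \cite{Ar}. It states that if a radial solution is bounded in $\dot H^1$ and $T<\infty$, then
\[
v(t)-\sum_{j=1}^{J'}\iota_jQ_{\lambda_j(t)}
\]
converges in $\dot H^1$ as $t\to T$, for some $J'\ge1$, signs $\iota_j$ and scales $\lambda_{J'}\ll\dots\ll\lambda_1\ll\sqrt{T-t}$. Our solution is bounded in $\dot H^1$. The inequality $r|f|\le\|\nabla f\|_{L^2}$ and Proposition \ref{one} force $J'=1$, $\iota_1=1$ and $\lambda_1/\lambda\to1$. This is \eqref{H1conv}.\qed

\appendix
\section{SOME COERCIVITY LEMMAS}

\begin{lem}\label{sob}
For radial $f$,
\begin{gather*}
\|rf\|+\|f/r\|+\|f\|_{L^4(B_1)}+\sup_{r\le1}r|f|\lesssim\|f\|_1,\qquad\|f\|_{L^\infty(B_1)}\lesssim\|f\|_3,\\
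\langle|f|,r^{-2}\rangle\lesssim\|f\|^{1/2}\|f\|_1^{1/2},\qquad\langle|f|,Q_\mu^2\rangle\lesssim\mu\|f\|_1.
\end{gather*}
\end{lem}

\begin{proof}
An integration by parts gives
\begin{equation}\label{conj}
\|f\|_1^2=\int|\nabla(f\sqrt\rho)|^2+\tfrac1{16}\|rf\|^2-\tfrac12\|f\|^2.
\end{equation}
The first estimate follows from the Hardy, Sobolev and radial Sobolev inequalities for $f\sqrt\rho$. The second follows from interior elliptic regularity and $H^3\subset L^\infty$. For the last two, use H\"older's inequality with $\|r^{-3/2}\|<\infty$ and $\|rQ_\mu^2\|\lesssim\mu$.
\end{proof}

\begin{lem}[Sub-coercivity]\label{coer}
There are a radial $\Psi\in C_c^\infty$ and $C>0$ such that, for all radial $f\in\dot H^1$,
\[
C^{-1}\|\nabla f\|_{L^2}^2\le(Hf,f)+C(f,\Phi)^2+C(f,\Psi)^2.
\]
\end{lem}

\begin{proof}
By stereographic projection, the radial eigenvalues of $-\Delta f=\theta Q^2f$ are $\theta=1,3,6,\dots$, and the first two eigenfunctions are $Q$ and $\Lambda Q$. Write $f=f_0+s_1Q+s_2\Lambda Q$, with $f_0$ orthogonal to both in $\dot H^1$. Then
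\[
(Hf,f)\ge\tfrac12\|\nabla f_0\|_{L^2}^2-Cs_1^2,\qquad|s_1|\lesssim|(f,Q^3)|,\qquad|s_2|\lesssim|(f,\Phi)|+|s_1|+\|\nabla f_0\|_{L^2}.
\]
This proves the inequality with $Q^3$ in place of $\Psi$. Since $\chi_RQ^3\to Q^3$ in $L^{4/3}$, we may take $\Psi=\chi_RQ^3$ with $R$ large.
\end{proof}

\begin{lem}[Control by the tension]\label{ell}
There is $\eta_0>0$ with the following property. Let $w=Q_\mu+\eps$ be smooth and radial on $\overline{B_1}$, with $\mu\le\eta_0$, $r|\eps|\le\eta_0$ and $(\eps,\Phi_\mu)=0$. Put
\[
F=\|\Delta w+w^3\|_{L^2(B_1)}+|\eps(1)|.
\]
Then
\[
\big\|Q_\mu^2|\eps|+Q_\mu\eps^2+|\eps|^3\big\|_{L^2(B_1)}\lesssim F,\qquad|\eps(r)|\lesssim F(1+|\log r|)^{1/2}.
\]
If $w$ and $\mu$ are $C^1$ functions of a parameter $s$, then $|\mu_s|\lesssim\|w_s\|_{L^2(B_1)}$.
\end{lem}

\begin{proof}
Rescale so that the bubble is $Q$ and the ball is $B_R$, with $R=1/\mu$. Below, $|\cdot|_2$ is the norm of $L^2(B_R)$. Let $g=H\eps=-(\Delta w+w^3)+3Q\eps^2+\eps^3$. Let $\Gamma$ be a second radial solution of $H\Gamma=0$, normalized by its Wronskian with $\Lambda Q$. Then $|\Gamma|\lesssim1+r^{-2}$, and
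\[
\eps(r)=\Gamma(r)\int_0^rg\Lambda Q\,x^3dx-\Lambda Q(r)\int_1^rg\Gamma\,x^3dx+c_0\Lambda Q(r).
\]
By Cauchy--Schwarz, the first two terms are $O(|g|_2(1+|\log r|)^{1/2})$. The orthogonality condition then gives $|c_0|\lesssim|g|_2$. It follows that
\[
|Q^2\eps|_2+|\Delta\eps|_2\lesssim|g|_2,\qquad|Q\eps^2|_2\le\eta_0|Q\eps/r|_2\lesssim\eta_0|g|_2.
\]
Since $r^3\eps'=\int_0^r\Delta\eps\,x^3dx$, Hardy's inequality gives $|\eps'/r|_2\le\frac12|\Delta\eps|_2$. Integrating by parts,
\[
|\eps^3|_2^2=\tfrac14R^4\eps(R)^6-\tfrac32\int_0^R\eps^5\eps'r^4dr\le\tfrac14\eta_0^4\eps(R)^2+\tfrac32\eta_0^2|\eps^3|_2\,|\eps'/r|_2.
\]
So $|\eps^3|_2\lesssim\eta_0^2(|\eps(R)|+|g|_2)$. For small $\eta_0$ we can absorb the nonlinear terms, and we get $|g|_2\lesssim|\Delta w+w^3|_2+|\eps(R)|$. Also
\[
|\eps(r)-\eps(R)|\le|\eps'/r|_2\big(\log(R/r)\big)^{1/2}.
\]
Scaling back gives the first two estimates.

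For the last one, return to the original variables and differentiate $(\mu w(\mu\,\cdot)-Q,\Phi)=0$ in $s$. This gives
\[
\frac{\mu_s}\mu\big[(\Lambda Q,\Phi)+O(\eta_0)\big]=-\mu\,(w_s(\mu\,\cdot),\Phi)=O\big(\mu^{-1}\|w_s\|_{L^2(B_1)}\big).\qedhere
\]
\end{proof}

\end{document}
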